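# Resonances of the Fabry–Pérot resonator and eigenvalues of the Fox–Li operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** A wave bouncing between two parallel mirrors escapes by diffraction at their edges. In 1963 Weinstein predicted the resulting resonances, and with them the leading eigenvalues of the paraxial model, the Fox–Li operator. We determine the asymptotics of both. The predicted power laws are correct, but the predicted constant in the loss is only the mean value of a nonconstant almost periodic function. The proof reduces both problems to a channel matrix and solves a Feshbach equation for the width. As applications we find the spectral radius of the Fox–Li operator and Lavine's energy width of a state between the mirrors.

## 1 Introduction

By the Fabry–Pérot resonator we mean the Dirichlet Laplacian $H$ on $\mathbb R^2\setminus\Sigma$, where $\Sigma=[-L,L]\times\{\pm\frac12\}$ and $L>0$ is fixed. Its resonances are the poles of the meromorphic continuation of $R(k)=(H-k^2)^{-1}$, taken between compactly supported cutoffs. The transverse modes are $e_n(y)=\sqrt2\sin n\pi(y+\frac12)$. The paraxial model of one transit between the mirrors is the Fox–Li operator [FL],
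$$
(\mathcal F_\omega f)(x)=\sqrt{\frac{\omega}{\pi i}}\int_{-1}^1e^{i\omega(x-y)^2}f(y)\,dy\qquad\text{on }L^2(-1,1).
$$

We describe both problems by a large parameter $\ell$ and a *characteristic value* $z$.

- **(FL)** Here $\ell=2\sqrt\omega$, and $z$ is characteristic if $e^{-iz}$ is an eigenvalue of $\mathcal F_\omega$.
- **(FP)** Here $\ell=L\sqrt{2\pi n}$, and $z$ is characteristic if $k=\sqrt{n^2\pi^2+2\pi nz}$ is a resonance of $H$ on functions with the parity of $e_n$ in $y$.

Weinstein [W] predicted that the small characteristic values are the Dirichlet eigenvalues of an interval of complex half-length $\ell+b_0$, where
$$
b_0=-\frac{e^{i\pi/4}\zeta(1/2)}{\sqrt\pi}\approx0.5826\,(1+i).
$$
To state the correct law, put $\alpha=e^{-i\pi/4}s$ and
$$
U_0(s)=\frac\alpha\pi\int_0^\infty\frac{\log(1-e^{-t^2})}{t^2+\alpha^2}\,dt .
$$
For $J,J'\ge1$ and $\sigma_J=\sqrt{2\pi J}$ let
$$
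v^0_J=\frac{e^{i\pi/4+U_0(\sigma_J)+i\ell\sigma_J}}{\sqrt{2\sigma_J}},\qquad r_J^0=\frac{v^0_J}{\sigma_J},\qquad \mathcal C^0_{JJ'}=\frac{v_J^0v_{J'}^0}{\sigma_J+\sigma_{J'}} .
$$
We shall see that $\|\mathcal C^0\|\le\frac12$ on $\ell^2(\mathbb N)$. Throughout, $(\cdot,\cdot)$ is the *bilinear* pairing. For $\epsilon=\pm1$ define
$$
B_\epsilon(\ell)=b_0+i\epsilon\,\big(r^0,(1+\epsilon\mathcal C^0)^{-1}r^0\big).\tag{1}
$$

**Theorem 1.1.** *There are $\delta,\ell_0>0$ such that the following holds for (FL) and for (FP) when $\ell\ge\ell_0$.*

1. *For each integer $1\le m\le\delta\ell/2$ there is a simple characteristic value*
$$
z_m=\Big(\frac{m\pi}{2(\ell+b_m)}\Big)^2,\qquad |b_m-b_0|\le\tfrac15 .
$$
*There are no others in $\{|z|<\delta^2/4,\ \operatorname{Im}z>-\delta/\ell\}$.*
2. *If $\ell\to\infty$ and $m=o(\sqrt\ell)$, then $b_m=B_\epsilon(\ell)+o(1)$ with $\epsilon=(-1)^{m+1}$.*
3. *$B_\epsilon$ is uniformly almost periodic with mean value $b_0$, and*
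$$
0<\liminf_{\ell\to\infty}\operatorname{Im}B_\epsilon(\ell)<\operatorname{Im}b_0<\limsup_{\ell\to\infty}\operatorname{Im}B_\epsilon(\ell).
$$

For fixed $m$, the corresponding eigenvalue $\lambda_m$ and resonance $k_{n,m}$ therefore satisfy
$$
-\log|\lambda_m|=\frac{m^2\pi^2}{16\,\omega^{3/2}}\Big(\operatorname{Im}B_\epsilon(2\sqrt\omega)+o(1)\Big),
$$
$$
-\operatorname{Im}k_{n,m}=\frac{m^2\pi^2}{4\sqrt2\,L^3(\pi n)^{3/2}}\Big(\operatorname{Im}B_\epsilon(L\sqrt{2\pi n})+o(1)\Big).
$$
The steps of the sequence $L\sqrt{2\pi n}$ tend to zero, so it sees the full oscillation of $B_\epsilon$. In both problems Weinstein's formula for the loss has the right order and the right mean, but it is false as an asymptotic equality.

We comment briefly on earlier work.

For the Fox–Li operator, existence of eigenvalues was studied in [NM, CH], approximate eigenvalues by Landau [Lan], and singular values in [BBIN]. The papers [BBIN, BGI] discuss Weinstein's formula as an open problem. To our knowledge no eigenvalue asymptotics had been proved.

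Lax and Phillips [LP] conjectured that trapped rays force resonances to approach the real axis. This fails for two strictly convex obstacles [I1]. It holds in the presence of very accurate quasimodes [TZ], and for certain degenerate isolated rays [I2]. Flat mirrors trap a whole band of rays, and the usual cut-off quasimodes have an error of order one, which is too large for [TZ]. Theorem 1.1 proves the conjecture for this resonator, with the exact rate.

For obstacles with parallel faces, such as two squares, [CSGS] bounds the cut-off resolvent above by $Ck$, and below by a constant along a sequence. For our mirrors we obtain the lower bound $c\sqrt k$. We do not treat thick mirrors or prove a matching upper bound. For bouncing ball states in closed billiards see [Ha, LBK, LZ].

Our Feshbach step resembles the treatment of Lavine's energy width [Lav] by Asch, Bourget, Cortés and Fernandez [ABCF], whose sojourn time bound we use in Section 5. They show that the width of a perturbed embedded eigenstate is much smaller than its energy uncertainty, because it solves a Feshbach equation. Only boundedness and continuity of the weighted reduced resolvent are needed.

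In this analogy the embedded state lives in a slow channel, and the continuum consists of the faster channels. For (FL) these are the time harmonics of Howland's space-time picture [Ho]. No coupling constant is given in advance: the small parameter is the momentum in the slow channel. The term added to $b_0$ in (1) is the weighted reduced resolvent.

The single-edge factorization and the constant $b_0$ are due to Weinstein, and reducing a two-edge problem to a modal system is classical [No]. Ripples on computed loss curves are also familiar in resonator optics. What we add is a proof, which shows that the ripples persist at leading order.

Section 2 reduces both problems to one channel matrix, and Section 3 proves Theorem 1.1. Section 4 concerns the spectral radius of $\mathcal F_\omega$, and Section 5 the sojourn time between the mirrors.

## 2 Reduction to a channel matrix

We write $\hat h(s)=\int h(x)e^{isx}dx$, $D=-i\,d/dx$, $I=(-\ell,\ell)$ and $z=p^2$. Put $\tau=1/(\pi n)$ for (FP). For (FL) put $\tau=0$ and read $1/n=0$, $n/2=\infty$. Define
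$$
q(u)=\sqrt{1+2\tau u},\qquad \varphi(u)=\frac{q(u)-1}{\tau},\qquad a(s)=\frac{1-e^{i\varphi(z-s^2)}}{q(z-s^2)},
$$
with $\varphi(u)=u$ if $\tau=0$. Let $T(z)=1_Ia(D)1_I$ for $\operatorname{Im}z>0$, continued analytically in $z$.

For (FL), a dilation by $\ell$ turns $\mathcal F_\omega$ into $1_Ie^{-iD^2}1_I$, so that $T(z)=1-e^{iz}\mathcal F_\omega$. The operator $\mathcal F_\omega$ has no eigenvalue $\lambda$ of modulus one, since an eigenfunction $g$ would satisfy $(e^{-is^2}-\lambda)\hat g=0$.

For (FP), let $R_0$ be the free resolvent and $\gamma$ the trace on $\Sigma$. Then
$$
R=R_0-R_0\gamma^{T}V^{-1}\gamma R_0,\qquad V=\gamma R_0\gamma^T .
$$
The single layer operator $V(k):\tilde H^{-1/2}(\Sigma)\to H^{1/2}(\Sigma)$ is a holomorphic Fredholm family, invertible for $k>0$ [SW]. Since $\gamma R_0$ has dense range on compactly supported functions, $R$ and $V^{-1}$ have the same poles with the same multiplicities.

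On densities with the parity of $e_n$, the operator $V$ is the compression of the Fourier multiplier
$$
\frac{i}{2\kappa}\big(1-e^{i(\kappa-n\pi)}\big),\qquad \kappa=\sqrt{k^2-\xi^2}.
$$
Substituting $\xi=\sqrt{2\pi n}\,s$ gives $\kappa=n\pi\,q(z-s^2)$, so $V=\frac{i}{2n\pi}T(z)$.

In both problems, then, the characteristic values are the poles of $T(z)^{-1}$, and $z=0$ is not among them. By density and symmetry it suffices to study $(f',T^{-1}f)$ for $f,f'\in C_c^\infty(I)$ with a common parity $\epsilon$.

In the rest of this section $p$ is small and lies in the open first quadrant. Let $\Lambda=1/a$. On the real line $|\Lambda|\asymp\langle s\rangle^d$, with $d=0$ for (FL) and $d=1$ for (FP).

The values of $\Lambda$ lie in a sector of opening less than $\pi$. For (FL) this is clear. For (FP), $-2\pi in\Lambda$ is the energy $\int_0^\infty(|w'|^2-\kappa^2|w|^2)\,dy$ of the decaying transverse solution with $w(\frac12)=1$, so it lies in the cone spanned by $1$ and $-k^2$. By Lax–Milgram, $T$ is invertible, and so is
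$$
W=1_{\mathbb R_+}\Lambda(D)1_{\mathbb R_+}:\tilde H^{d/2}(\mathbb R_+)\to H^{-d/2}(\mathbb R_+).
$$

For $\operatorname{Re}\alpha>0$, where again $\alpha=e^{-i\pi/4}s$, set
$$
U(s)=\frac\alpha\pi\int_0^\infty\frac{\log\big(1-e^{i\varphi(z+it^2)}\big)}{t^2+\alpha^2}\,dt,\qquad a_+(s)=\frac{e^{U(s)}}{\big(q(z)+\sqrt{2\tau}\,s\big)^{1/2}} .\tag{2}
$$

**Lemma 2.1.** *$U$ extends to a bounded holomorphic function on the upper half-plane, and $a(s)=a_+(s)a_+(-s)$ on $\mathbb R$. For $\operatorname{Im}s,\operatorname{Im}s'>0$,*
$$
\big(e^{is'x},W^{-1}e^{isx}\big)=\frac{i\,a_+(s)a_+(s')}{s+s'} .
$$

**Proof.** The function $G(w)=\log(1-e^{i\varphi(z-w^2)})$ is even, holomorphic and bounded in the double sector $-3\pi/8\le\arg(\pm w)\le0$. It decays exponentially on interior rays, and $U$ is its Cauchy integral along $e^{-i\pi/4}\mathbb R$.

Turning this line inside the sector shows that $U$ is bounded for $-\pi/4\le\arg s\le3\pi/4$. Plemelj's formula gives $U(s)+U(-s)=G(s)$, which continues $U$ boundedly to $3\pi/4\le\arg s\le\pi$. Together with $q(z)^2-2\tau s^2=q(z-s^2)^2$, this proves the factorization.

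The function $\hat h(s')=ia_+(s)a_+(s')/(s+s')$ is the transform of an element $h$ of $\tilde H^{d/2}(\mathbb R_+)$. Moreover $\Lambda\hat h-i/(s+s')$ is holomorphic and polynomially bounded for $\operatorname{Im}s'<0$. Hence $Wh=e^{isx}$. ∎

Next we expand the kernel of $\Lambda(D)$, using
$$
\Lambda=\tfrac12q+\tfrac i2\,q\cot\tfrac\varphi2 .
$$
The second term is meromorphic in $s$. Its poles in the upper half-plane, and its residues multiplied by $i$, are
$$
s_J=\sqrt{z+2\pi J(1-J/n)},\qquad \nu_J=\frac{(1-2J/n)^2}{2s_J},\qquad J\in\mathbb Z,\ J<n/2 .
$$
We call $J=0$ the slow channel; there $s_0=p$. The channels $J\ge1$ are open and the channels $J<0$ are closed.

If $\tau=0$ the first term is constant. If $\tau>0$ it has a cut $s_t=K+it$, $t>0$, where $K=q(z)/\sqrt{2\tau}$. The cut contributes a density $\nu_t$, holomorphic in $z$, with
$$
|\nu_t|=\frac{|2\tau t(2K+it)|^{1/2}}{2\pi}\le C(1+t).
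$$

Let $\mathcal J$ be the disjoint union of the channels, with counting measure, and the cut, with measure $dt$. Close the contour along circles that avoid the poles. This shows that the kernel of $\Lambda(D)$, as a distribution on $x\ne0$, is
$$
\int_{\mathcal J}\nu_j\,e^{is_j|x|}\,dj .\tag{3}
$$
Define
$$
v_j=e^{i\pi/4}\sqrt{\nu_j}\,a_+(s_j)e^{i\ell s_j},\qquad \mathcal C(j,j')=\frac{v_jv_{j'}}{s_j+s_{j'}},\qquad \phi_j=\sqrt{\nu_j}\,\hat f(-s_j),
$$
and define $\phi'$ from $f'$ in the same way. Below, $\phi_j$ always comes with a factor $e^{i\ell s_j}$. The resulting sums converge absolutely, because $f$ is smooth and supported strictly inside $I$.

**Proposition 2.2.** *$\mathcal C$ is bounded on $L^2(\mathcal J)$. If $1+\epsilon\mathcal C$ is invertible, then*
$$
(f',T^{-1}f)=(f',\Lambda(D)f)-2(\phi',\mathcal C\phi)+2\epsilon\big(\mathcal C\phi',(1+\epsilon\mathcal C)^{-1}\mathcal C\phi\big).\tag{4}
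$$

**Proof.** Put $(Ah)_j=\sqrt{\nu_j}\,e^{i\ell s_j}\hat h(s_j)$ for $h\in L^2(\mathbb R_+)$. We first check that $A$ is bounded.

- For $\tau>0$ it is Hilbert–Schmidt.
- For $\tau=0$ the same holds for its part with $J\le0$. For $J\ge1$, the weight $|\nu_J|$, the height $\operatorname{Im}s_J$ and the spacing of the $s_J$ are all comparable to $1/|s_J|$, with constants depending on $z$. So $\sum|\nu_J|\delta_{s_J}$ is a Carleson measure, and Carleson's embedding theorem applies.

By Lemma 2.1, $AW^{-1}A^T=\mathcal C$, so $\mathcal C$ is bounded.

Let $g=T^{-1}f$. Then $a(D)g=f+h$, where $h$ has parity $\epsilon$ and is supported in $|x|\ge\ell$. Thus $g=\Lambda(D)(f+h)$, and this vanishes for $x>\ell$. Write $h_1(x)=h(\ell+x)$ for $x>0$. By (3), the vanishing reads
$$
Wh_1+\epsilon A^TAh_1=-A^T\phi .
$$
Hence $Y=Ah_1$ satisfies
$$
(1+\epsilon\mathcal C)Y=-\mathcal C\phi.\tag{5}
$$
Finally, $(f',g)=(f',\Lambda(D)f)+2(\phi',Y)$. Inserting $Y=-\mathcal C\phi-\epsilon\mathcal CY$ and using the symmetry of $\mathcal C$ gives (4). ∎

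## 3 The Feshbach equation for the slow channel

We continue (4) to the connected set
$$
\mathcal P=\{p:\ 0<|p|<\delta,\ \operatorname{Im}p^2>-\delta/\ell\}.
$$
Square roots of $\nu_0$ are chosen locally; the choice does not affect (4). For $j\ne0$, the points $s_j$ depend holomorphically on $z$ and stay in
$$
\Omega=\{|s|\ge1,\ -\pi/8\le\arg s\le5\pi/8\}.
$$

**Lemma 3.1.** *For $s\in\Omega$, the function $e^{U(s)}$ continues holomorphically to all small $p$, and so does $\mathcal C(0,0)$. As $(p,\tau)\to0$,*
$$
e^{U(s)}=e^{U_0(s)}(1+o(1))\ \text{ uniformly on }\Omega,\qquad \mathcal C(0,0)=e^{2ip(\ell+b_0+o(1))}.
$$
*The function $U_0$ is bounded and Lipschitz on $\Omega$, and $\operatorname{Re}U_0(s)<0$ for $s>0$.*

**Proof.** For small $\tau$, the function
$$
N(u)=\log\frac{1-e^{i\varphi(u)}}{-iu},\qquad N(0)=0,
$$
is holomorphic on the half-strip $|\operatorname{Re}u|\le1$, $\operatorname{Im}u\ge-1$. Put $\beta=e^{-i\pi/4}p$, so that $\beta^2=-iz$. The elementary integral
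$$
\frac\alpha\pi\int_0^\infty\frac{\log(t^2+\beta^2)}{t^2+\alpha^2}\,dt=\log(\alpha+\beta)
$$
turns (2) into
$$
e^{U(s)}=(\alpha+\beta)\exp\Big(\frac\alpha\pi\int_0^\infty\frac{N(z+it^2)}{t^2+\alpha^2}\,dt\Big).\tag{6}
$$
This gives the continuation for $s\in\Omega$.

For $t\ge2$ we have $\operatorname{Im}\varphi(z+it^2)\ge ct$ and $|\log(t^2-iz)-\log t^2|\le C|z|/t^2$. So the difference between $N(z+it^2)$ and its value at $z=\tau=0$ tends to zero in $L^1(dt)$. Since $|t^2+\alpha^2|\ge c|\alpha|^2$ on $\Omega$, the first asymptotic formula follows.

The same lower bound shows that $U_0$ and its derivative are bounded on $\Omega$. For $s>0$,
$$
\operatorname{Re}\frac{\alpha}{t^2+\alpha^2}=\frac{s(t^2+s^2)}{\sqrt2\,(t^4+s^4)}>0,
$$
which gives the sign of $\operatorname{Re}U_0$.

At $s=p$ we have $\alpha=\beta$, and the integrand in (6) is $N(u)/(-iu)$ with $u=z+it^2$. This is holomorphic in $z$ near $0$. By dominated convergence and an integration by parts, its integral tends to
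$$
\int_0^\infty\frac1{t^2}\log\frac{1-e^{-t^2}}{t^2}\,dt=\int_0^\infty\Big(\frac1{e^u-1}-\frac1u\Big)\frac{du}{\sqrt u}=\sqrt\pi\,\zeta(\tfrac12).
$$
Thus $e^{U(p)}=2\beta\,e^{ip(b_0+o(1))}$. Insert this into
$$
\mathcal C(0,0)=\frac{i\,e^{2U(p)+2i\ell p}}{4p^2\,\big(q(z)+\sqrt{2\tau}\,p\big)},
$$
and use $i\beta^2=p^2$ and $q(z)+\sqrt{2\tau}\,p=1+o(|p|)$. ∎

Let $\mathcal C^\perp$ be the restriction of $\mathcal C$ to $j\ne0$. Put $r_j=v_j/(s_j+p)$, so that $\mathcal C(0,j)=v_0r_j$.

**Lemma 3.2.** *If $\delta$ is small and $\ell$ is large, then on $\mathcal P$*
$$
\|\mathcal C^\perp\|\le0.51,\qquad\|r\|^2\le0.083 .
$$
*The closed channels and the cut contribute $O(\ell^{-1/2})$ in norm to $\mathcal C^\perp$ and to $r$. The matrix with entries $|\mathcal C^0_{JJ'}|$ has norm at most $\frac12$, and $\|r^0\|^2\le0.083$.*

**Proof.** In this proof, $o(1)$ refers to $\delta\to0$ and $\ell\to\infty$. For an open channel put $\sigma_J=\sqrt{2\pi J(1-J/n)}$ and $\sigma_0=0$; for $\tau=0$ this agrees with the introduction. We have $s_J=\sigma_J+O(|z|/\sigma_J)$ and $|e^{2i\ell s_J}|\le e^{C\delta}$. Lemma 3.1 and the concavity of $J\mapsto\sigma_J$ give
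$$
|v_J|^2\le(1+o(1))\frac{1-2J/n}{2\sigma_J}\le(1+o(1))\frac{\sigma_J-\sigma_{J-1}}{2\pi}.\tag{7}
$$
Also,
$$
\sum_{J'}\frac{\sigma_{J'}-\sigma_{J'-1}}{(\sigma_J+\sigma_{J'})\sqrt{\sigma_{J'}}}\le\int_0^\infty\frac{dt}{(\sigma_J+t)\sqrt t}=\frac\pi{\sqrt{\sigma_J}} .
$$
Schur's test, with the vector $((\sigma_J-\sigma_{J-1})/\sigma_J)^{1/2}$, therefore bounds the open block by $\frac12+o(1)$.

Since $1-2x\le(1-x)^{3/2}$ on $[0,1]$, the first inequality in (7) gives
$$
\sum_{J\ge1}|r_J|^2\le(1+o(1))\frac{\zeta(3/2)}{2(2\pi)^{3/2}},\qquad \frac{\zeta(3/2)}{2(2\pi)^{3/2}}=0.08293\ldots
$$
For $\mathcal C^0$ and $r^0$ these estimates hold without the $o(1)$.

On the closed channels $|v_J|^2\le CJ^2e^{-\ell\sqrt{|J|}}$, and on the cut $|v_t|^2\le C(1+t)e^{-2\ell t}$. So the integral of $|v_j|^2$ over these indices is $O(1/\ell)$. On $\Omega$ we have $|s+s'|\ge c(|s|+|s'|)$. Hence every block involving these indices has Hilbert–Schmidt norm $O(\ell^{-1/2})$. ∎

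We can now define the weighted reduced resolvent
$$
F_\epsilon(p)=\big(r,(1+\epsilon\mathcal C^\perp)^{-1}r\big).
$$
It is holomorphic on $\mathcal P$, and $|F_\epsilon|<0.17$.

**Proposition 3.3.** *For small $\delta$ and large $\ell$, the Feshbach function of $1+\epsilon\mathcal C$ in the slow channel is*
$$
S_\epsilon(p)=1+\epsilon\,e^{2ip(\ell+b_\epsilon(p))},\tag{8}
$$
*where $b_\epsilon$ is holomorphic on $\mathcal P$ and $|b_\epsilon-b_0|\le\frac15$. Formula (4) holds on $\mathcal P$ as an identity of meromorphic functions. If $\ell\to\infty$ and $\ell|p|^2\to0$, then $b_\epsilon(p)-B_\epsilon(\ell)\to0$.*

**Proof.** Since $v_0^2=2p\,\mathcal C(0,0)$, the Schur complement is
$$
1+\epsilon\mathcal C(0,0)-v_0^2F_\epsilon=1+\epsilon\,\mathcal C(0,0)\,(1-2\epsilon pF_\epsilon).
$$
By Lemma 3.1 it has the form (8), with
$$
b_\epsilon(p)=b_0+i\epsilon F_\epsilon(p)+o(1)\qquad\text{as }(p,\tau)\to0 .\tag{9}
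$$
This gives the bound on $b_\epsilon$.

In (4), the functions $\mathcal C\phi$, $\mathcal C\phi'$ and $(\phi',\mathcal C\phi)$ continue holomorphically, by absolute convergence. It remains to continue $(f',\Lambda(D)f)$. Subtract from $\Lambda$ the term $i/(z-s^2)$, whose kernel $e^{ip|x|}/(2p)$ is holomorphic for $p\ne0$. In the remaining Fourier integral, move the real line to the contour that follows $e^{-i\pi/4}\mathbb R$ for $|s|\le1$ and is horizontal beyond. On this contour the integrand is holomorphic for small $z$ and decays rapidly. Thus (4) extends to $\mathcal P$.

For the last claim, take a sequence with $\ell\to\infty$ and $\ell|p|^2\to0$. For fixed $J$,
$$
\ell\,\big|s_J-\sqrt{2\pi J}\big|\le C_J\,\ell\,(|p|^2+\tau)\to0 .
$$
Pass to a subsequence on which every phase $e^{i\ell\sqrt{2\pi J}}$ converges. The open entries of $r$ and $\mathcal C^\perp$ then have the same limits as those of $r^0$ and $\mathcal C^0$.

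By (7), the squared entries of $r$, and of each column of $\mathcal C^\perp$, are dominated by $CJ^{-3/2}$. The other indices are negligible by Lemma 3.2. Hence the vectors converge in norm and the matrices converge strongly. The Neumann series converge uniformly, so
$$
F_\epsilon-\big(r^0,(1+\epsilon\mathcal C^0)^{-1}r^0\big)\to0 .
$$
Every sequence has such a subsequence, and (9) finishes the proof. ∎

**Proof of Theorem 1.1.**

*Location.* By (4), a characteristic value of parity $\epsilon$ comes from a zero of $S_\epsilon$. The zeros are the solutions of
$$
p\,\big(\ell+b_\epsilon(p)\big)=\frac{m\pi}2,\qquad m\in\mathbb Z,\quad\epsilon=(-1)^{m+1}.\tag{10}
$$
If $0<|z|<\delta^2/4$ and we choose the root $p$ with $\operatorname{Re}p\ge0$, then necessarily $1\le m\le\delta\ell/2$.

Fix such an $m$ and put $p^*=m\pi/(2(\ell+b_0))$. Every solution of (10) lies in the disc $|p-p^*|<|p^*|/(2\ell)$. The closed disc is contained in $\mathcal P$, because $|\operatorname{Im}p^2|\le C\delta^2/\ell$ there. On its boundary,
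$$
|p\,(b_\epsilon-b_0)|\le\frac{|p|}5<\Big|p\,(\ell+b_0)-\frac{m\pi}2\Big| .
$$
By Rouché's theorem, (10) has exactly one solution $p_m$, and it is a simple zero. Since $|p_m-m\pi/(2\ell)|\le C\delta/\ell$, these solutions are distinct. Set $b_m=b_\epsilon(p_m)$ and $z_m=p_m^2$.

*Each zero is a pole.* At $p_m$, the operator $(1+\epsilon\mathcal C)^{-1}$ has a simple pole. Its residue is a nonzero multiple of $YY^T$, where $Y$ is the null vector
$$
Y_0=1,\qquad Y^\perp=-\epsilon v_0(1+\epsilon\mathcal C^\perp)^{-1}r .
$$
So the residue of (4) is a nonzero multiple of $(\phi',Y)(\phi,Y)$, and we must find $f$ with $(\phi,Y)\ne0$.

At $p_m$ we have $|v_0|\le C$. The equation $Y=-\epsilon\mathcal CY$ then gives $|Y_j|\le C|v_j|$ for $j\ne0$. Fix an even function $\theta\in C_c^\infty(-1,1)$ with $\theta\ge0$ and $\theta=1$ on $[-\frac12,\frac12]$. Take
$$
f(x)=\theta(x/\ell)\,\sin\frac{m\pi(x+\ell)}{2\ell}.
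$$
On $I$ we have $e^{-ip_mx}=e^{-im\pi x/(2\ell)}(1+O(\delta))$, so $|\phi_0|\ge c\ell$.

For the open channels, integration by parts gives $|\phi_J|\le C\ell(\ell\sigma_J)^{-4}$. For the closed channels and the cut,
$$
|\phi_jv_j|\le C\ell\,|\nu_j|\,e^{-c\ell\operatorname{Im}s_j}.
$$
Therefore $\int_{j\ne0}|\phi_jY_j|\,dj=O(1)$, and $(\phi,Y)\ne0$ for large $\ell$. Thus $T^{-1}$ has a simple pole at $z_m$ with residue of rank one. This proves part 1.

Part 2 follows from Proposition 3.3, since $\ell|p_m|^2=O(m^2/\ell)$.

*Oscillation.* Expand (1) in its Neumann series. By Lemma 3.2, this writes $B_\epsilon-b_0$ as an absolutely convergent sum of exponentials
$$
e^{2i\ell(\sigma_{J_0}+\dots+\sigma_{J_k})},\qquad k\ge0,\quad J_i\ge1,\quad\sigma_J=\sqrt{2\pi J}.
$$
The sum of the moduli of the coefficients is at most $0.166<\operatorname{Im}b_0$. All frequencies are positive, so the mean value of $B_\epsilon$ is $b_0$.

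The lowest frequency $2\sigma_1$ occurs exactly once, with the nonzero coefficient $-\epsilon\,e^{2U_0(\sigma_1)}/(2\sigma_1^3)$. Hence $\operatorname{Im}B_\epsilon$ is a nonconstant almost periodic function. Its mean value therefore lies strictly between its lower and upper limits. This proves part 3. ∎

## 4 The spectral radius of the Fox–Li operator

The mode that survives longest belongs to the eigenvalue of largest modulus. We show that this is $\lambda_1$.

**Theorem 4.1.** *There is $c>0$ such that, for large $\omega$, every eigenvalue of $\mathcal F_\omega$ with $|\lambda|\ge1-c/\omega$ is one of the $\lambda_m=e^{-iz_m}$. The eigenvalue $\lambda_1$ is the only one of maximal modulus, and the spectral radius is*
$$
1-\frac{\pi^2}{16\,\omega^{3/2}}\Big(\operatorname{Im}B_{+}(2\sqrt\omega)+o(1)\Big).
$$

**Proof.** We use an elementary argument of Logvinenko–Sereda type. Suppose that $\lambda=e^{-iz}$, with $|\operatorname{Re}z|\le\pi$, is an eigenvalue with $|\lambda|\ge1-c/\omega$ which is not one of the $\lambda_m$. By Theorem 1.1, $|\operatorname{Re}z|\ge\delta^2/8$ for large $\ell$.

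Let $g\in L^2(I)$ be a normalized eigenfunction. The function $(e^{-iD^2}-\lambda)g$ is supported outside $I$, so
$$
1-|\lambda|^2=\|(e^{-iD^2}-\lambda)g\|^2 .
$$
For small $\eta>0$ let
$$
Z=\{s\in\mathbb R:\ |e^{-is^2}-\lambda|\le\eta/\ell\}.
$$
On $Z$, the number $s^2$ is within $C\eta/\ell$ of $\operatorname{Re}z+2\pi\mathbb Z$. In particular $|s|\ge\delta/4$ there. Consequently every interval $Q$ of length $1/\ell$ satisfies $|Z\cap Q|\le C_\delta\eta/\ell$.

Partition $\mathbb R$ into such intervals. We have
$$
\sup_Q|\hat g|^2\le2\ell\int_Q|\hat g|^2+\frac2\ell\int_Q|\hat g'|^2,\qquad\|\hat g'\|\le\ell\|\hat g\| .
$$
Summing over $Q$ gives $\int_Z|\hat g|^2\le4C_\delta\eta\|\hat g\|^2$. Fix $\eta$ so that $4C_\delta\eta\le\frac12$. Then
$$
1-|\lambda|^2\ge\frac{\eta^2}{2\ell^2}=\frac{\eta^2}{8\omega},
$$
which is a contradiction if $c$ is small.

Finally, uniformly in $m$,
$$
-\log|\lambda_m|=\frac{m^2\pi^2}{2\ell^3}\big(\operatorname{Im}b_m+O(1/\ell)\big),\qquad0.38<\operatorname{Im}b_m<0.79 .
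$$
Since $4\cdot0.38>0.79$, the largest modulus occurs only at $m=1$. Theorem 1.1(2) gives its asymptotics. ∎

## 5 Sojourn time between the mirrors

For a normalized state $\psi$ and $E\in\mathbb R$, Lavine's energy width is
$$
\Delta E=\inf\{\eta>0:\ 2\eta\operatorname{Im}\langle\psi,(H-E-i\eta)^{-1}\psi\rangle\ge1\}.
$$
The quantity compared with $1$ is nondecreasing in $\eta$. By [ABCF, Section 2], the sojourn time satisfies
$$
\mathcal T(H,\psi)=\int_{\mathbb R}|\langle\psi,e^{-itH}\psi\rangle|^2dt\ \ge\ \frac1{\Delta E}.
$$

Fix $m$, and let $\psi_0(x)=L^{-1/2}\sin\frac{m\pi(x+L)}{2L}$ on $[-L,L]$. Let $\psi=\psi_0(x)e_n(y)$ between the mirrors and $\psi=0$ elsewhere. Write $k_{n,m}^2=E_n-i\Gamma_n$. By Theorem 1.1,
$$
\Gamma_n=\frac{m^2\pi^2}{2L^3\sqrt{2\pi n}}\Big(\operatorname{Im}B_\epsilon(L\sqrt{2\pi n})+o(1)\Big).
$$

**Theorem 5.1.** *As $n\to\infty$, the energy width of $\psi$ at $E_n$ is $(1+o(1))\Gamma_n$. Moreover, if $\chi$ is a compactly supported cutoff equal to $1$ between the mirrors, then*
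$$
\mathcal T(H,\psi)\ge\frac{1-o(1)}{\Gamma_n},\qquad\big\|\chi R(\sqrt{E_n})\chi\big\|\ge\frac{1-o(1)}{\Gamma_n}\ge c\sqrt n .
$$

**Proof.** Take $k^2=E_n+i\eta$ with $0<\eta\le2\Gamma_n$. Put $u=R(k)\psi$ and $\xi=\sqrt{k^2-n^2\pi^2}=\sqrt{2\pi n}\,p$. Let $G$ be convolution with $\frac i{2\xi}e^{i\xi|x|}$. The function
$$
h=-2e_n'(\tfrac12)\,u(\cdot,\tfrac12)
$$
is supported in $|x|\ge L$. Green's formula in $y$ gives
$$
\int_{-1/2}^{1/2}u\,e_n\,dy=G(\psi_0+h).
$$

On $|x|>L$, the derivative $\partial_yu$ is continuous across $y=\frac12$. The Dirichlet-to-Neumann symbols of the two sides add up to $-2\pi in\Lambda$, and $e_n'(\frac12)^2=2n^2\pi^2$. After the dilation of Section 2, continuity therefore says
$$
\Lambda(D)h+\frac i{z-D^2}\,\psi_0=0\qquad\text{outside }I .
$$
This is the equation that led to (5), with $f=\psi_0$ and with $\phi$ replaced by its slow component.

Put $\rho=e^{2ip(\ell+b_\epsilon(p))}$. By (8), the slow diagonal entry of $(1+\epsilon\mathcal C)^{-1}\mathcal C$ is $\rho/(1+\epsilon\rho)$. Returning to the original variables, we obtain
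$$
\langle\psi,R(k)\psi\rangle=(\psi_0,G\psi_0)-\frac{i\,\hat\psi_0(-\xi)^2}{\xi}\,\frac{\rho}{1+\epsilon\rho}.\tag{11}
$$

As $n\to\infty$ we have $\xi\to m\pi/(2L)$, $\hat\psi_0(-\xi)^2\to\epsilon L$ and $(\psi_0,G\psi_0)=O(1)$. Let $\xi_m=\sqrt{2\pi n}\,p_m$, so that $|\xi-\xi_m|\asymp n^{-1/2}$. Proposition 3.3 gives $b_\epsilon(p)-b_m\to0$. Hence, by (10),
$$
\rho\to-\epsilon,\qquad1+\epsilon\rho=-2iL(\xi-\xi_m)(1+o(1)).
$$
Substituting in (11) yields, uniformly in $\eta$,
$$
\langle\psi,R(k)\psi\rangle=\frac{1+o(1)}{k_{n,m}^2-k^2}=\frac{i\,(1+o(1))}{\Gamma_n+\eta}.
$$
Thus $2\eta\operatorname{Im}\langle\psi,R(k)\psi\rangle$ crosses the value $1$ at $\eta=(1+o(1))\Gamma_n$. This gives the energy width and the bound on $\mathcal T$. Letting $\eta\to0$ gives the bound on the resolvent. ∎
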